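\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbf A}\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}\newcommand{\Gm}{\mathbf G_m}
\newcommand{\LL}{\mathbf L}\newcommand{\PP}{\mathbf P}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}
\newcommand{\Ql}{\mathbf Q_\ell}
\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}\newcommand{\cD}{\mathcal D}
\newcommand{\Vol}{\mathscr V}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\supp}{supp}
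\DeclareMathOperator{\Exp}{Exp}\DeclareMathOperator{\Log}{Log}

\title[Rational curves and Tamagawa numbers]{Rational curves and Tamagawa numbers of Fano varieties without accumulating maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G05, 14J45, 14H10, 11G50}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex Fano variety with $H_2(X,\Z)\simeq\Z$ and without accumulating maps, in the sense of Fujita invariants. We prove the Manin--Peyre conjecture over $\F_q(t)$, with a power saving and with equidistribution, for almost all reductions of $X$. We also prove that the normalized classes of the spaces of rational curves on $X$ converge to the value predicted by Bourqui's motivic Tamagawa volume, and that these spaces have the rational homology of the spaces of continuous maps in a range linear in the degree.
\end{abstract}
\maketitle

\section{Introduction}

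The conjecture of Manin and Peyre predicts the number of rational points of bounded height on a Fano variety, with a leading constant given by a Tamagawa volume. When $X$ is defined over $\F_q$, its points over $\F_q(t)$ are the morphisms $\PP^1\to X$. The conjecture then concerns the number of $\F_q$-points of the spaces $M_e$ of morphisms of degree $e$. Bourqui \cite{Bou10} constructed a motivic Tamagawa volume which specializes to that of Peyre. He asked whether it describes the classes of the $M_e$ themselves, and how the two predictions are related.

These questions have so far been answered family by family, with the help of a group action or of explicit equations. The known cases include flag varieties \cite{Pey12}, toric varieties \cite{Bou09,Bou11}, split quintic del Pezzo surfaces \cite{BFG} and, in a restricted form, split quartic del Pezzo surfaces \cite{DLTT}. For hypersurfaces, the circle method applies when the number of variables is exponential in the degree \cite{Lee,BS,BB}. Under conditions on the constant field, Hase-Liu \cite{Has26} lowered this to a quadratic bound, and Sawin \cite{Saw} to a linear bound for Fermat hypersurfaces.

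In this paper we prove both predictions for every Fano variety $X$ of characteristic zero which has $H_2(X,\Z)\simeq\Z$ and no accumulating maps. These are the maps from which the conjectural exceptional set is built \cite{LST}. Nothing is assumed about the equations or the automorphisms of $X$. Almost all reductions of $X$ satisfy the Manin--Peyre formula, with a power saving and with equidistribution (Theorem \ref{thm:count}). The normalized classes of the $M_e$ converge to the value given by the motivic Tamagawa volume (Theorem \ref{thm:mot}). Both results rest on a homological form, with a linear range, of the stability property studied by Segal \cite{Seg} and by Cohen, Jones and Segal \cite{CJS} (Theorem \ref{thm:top}).

The idea of counting points through homological stability goes back to Ellenberg and Venkatesh \cite{EV} and is used in \cite{DLTT}. To carry it out for an arbitrary $X$, we use rescalings and degenerations of the source curve. Section \ref{sec:dim} shows that insufficiently free curves have codimension linear in $e$. In characteristic zero this follows the method of Lehmann, Riedl and Tanimoto \cite{LRT}. A degeneration to chains of curves of bounded degree then carries the estimate to almost all characteristics. Section \ref{sec:local} adapts Drinfeld's models of arc spaces \cite{Dri} to quasi-maps. In Section \ref{sec:equi}, hyperbolic localization shows that, in a linear range, the cohomology of the space of curves with prescribed jets depends neither on the jets nor on the characteristic. Section \ref{sec:top} computes this cohomology over $\C$, and Section \ref{sec:count} computes the trace of Frobenius on it.

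One step, Proposition \ref{prop:runge}, is an approximation theorem with no range. It uses the technique of inserting many small bubbles, as in Donaldson \cite{Don} and Gournay \cite{Gou}. Closely related questions are treated in the recent preprints \cite{HW,Sta}. We claim no novelty for that proposition, and prove it in the form we need. The linear range comes from a separate superadditivity estimate, Proposition \ref{prop:double}.

We do not treat higher Picard rank, accumulating subvarieties or base curves of positive genus. The set of excluded characteristics is not effective.

\tableofcontents

\section{Reminders and notation}

\subsection{Spaces of rational curves}

Let $X\subsetneq\PP^N$ be a smooth complex Fano variety of dimension $n\geq2$ with $H_2(X,\Z)\simeq\Z$. The degrees of homology classes form a group $h\Z$, and all degrees of maps are taken in $h\Z$. A curve of degree $e$ has anticanonical degree $\iota e$, where $\iota\in\Q_{>0}$.

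We fix a prime $\ell$ and a smooth projective model of $X$ over the spectrum $S$ of a finitely generated subring of $\C$. Its geometric fibres are simply connected. After shrinking $S$, we may assume that $S$ is smooth over $\Z[1/\ell]$, that each geometric fibre contains a very free curve and only curves with degree in $h\Z$, and that $T_X(A)$ is globally generated on each fibre for a fixed $A>0$. We also write $X$ for a fibre when no confusion can arise. The letters $c,C$ denote positive constants which may change from line to line. They depend only on the model, as do implied constants and the meaning of ``$e$ large''.

Let $M_e$ be the scheme of morphisms $\PP^1\to X$ of degree $e$, and put $d(e)=\iota e+n$. For $y\in M_e$, let $\mu(y)$ be the least degree of a summand of $y^*T_X$. The map $y$ is free if $\mu(y)\geq0$ and very free if $\mu(y)\geq1$. The very free locus is denoted by $M_e^\circ$. For an effective divisor $D\subset\PP^1$, let $J_D$ be the scheme of morphisms $D\to X$. The restriction map $\ev_D\colon M_e\to J_D$ is smooth where $\mu\geq\deg D-1$. Its fibre over $\eta$ is denoted by $M_e(\eta)$. We refer to \cite{Kol} for the deformation theory of rational curves.

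\subsection{Fujita invariants}

Let $f\colon Y\to X$ be generically finite onto its image, with $Y$ a smooth complex projective variety of positive dimension. Let $a(Y)$ be the least $a$ such that $K_Y-af^*K_X$ is pseudo-effective. One calls $f$ \emph{accumulating} if $a(Y)\geq1$ and $f$ is not birational onto $X$.

\begin{hyp}\label{hyp}
The complex variety $X$ has no accumulating map.
\end{hyp}

An argument of Lehmann and Tanimoto, given in \cite[\S2]{Has25}, shows that it suffices to test resolutions of proper subvarieties. The numbers $a(Y)$ satisfy the ascending chain condition \cite{HL}. So under Hypothesis \ref{hyp} there is $a_0<1$ with $a(Y)\leq a_0$ whenever $f$ is not birational onto $X$.

\subsection{The classical and motivic Tamagawa volumes}

For $s\in S(\F_q)$, the Tamagawa volume of the constant family $X_s\times\PP^1$ is
\[
\Vol(X_s)=q^n\prod_{v}\bigl(1-q_v^{-1}\bigr)\frac{|X_s(\F_{q_v})|}{q_v^n},
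\]
where $v$ runs over the closed points of $\PP^1_{\F_q}$ and $q_v=q^{\deg v}$. Over the function field of $S$, the motivic volume of \cite[\S5.4]{Bou10} is
\begin{equation}\label{eq:vmot}
\Vol_{\rm mot}(X)=\LL^n\prod_{r\geq1}\Bigl[(1-\LL^{-r})\frac{\Phi_r(X)}{\LL^{rn}}\Bigr]^{\psi_r}.
\end{equation}
Here $\Phi_r$ is the $r$-th Adams operation and $\sum_{r\mid m}r\psi_r=1+\LL^m$. The product converges in the rational Grothendieck ring of Chow motives, completed with respect to the degree of the $\ell$-adic virtual Poincar\'e polynomial. Thus a sequence tends to zero when the weights of its $\ell$-adic realizations tend to $-\infty$.

\subsection{Nearby cycles}

We write $\Psi$ for nearby cycles over a strictly henselian trait $T$. A complex $\cF$ is in ${}^pD^{\leq a}$ if $\dim\supp\cH^j(\cF)\leq a-j$ for all $j$. We use three facts.
\begin{itemize}
\item[(N1)] If $\cF\in{}^pD^{\leq a}$ and $Y$ is locally closed, then $H^i_c(Y,\cF)=0$ for $i>a+\dim(Y\cap\supp\cF)$. The functor $\Psi$ preserves ${}^pD^{\leq a}$. It commutes with smooth pullback, proper pushforward and external tensor products \cite[\S4]{Ill}.
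\item[(N2)] If $T$ and a scheme $Y$ of finite type are defined over a field, a complex on $Y\times T$ pulled back from $Y$ has no vanishing cycles \cite[Th.\ finitude, 2.16]{SGA}.
\item[(N3)] Let $\Gm$ act on an affine $T$-scheme $Y$ of finite type, with fixed locus $Y^0$ and attracting locus $Y^+$. On equivariant complexes, restriction to $Y^+$ followed by direct image with compact supports to $Y^0$ commutes with $\Psi$, through the natural base change map. This is Richarz's extension \cite{Ric} of Braden's hyperbolic localization theorem.
\end{itemize}
We call a complex depending on $e$ \emph{negligible} if, for some $c>0$ and all large $e$, it has no cohomology in degrees above $(2\iota-c)e$.

\section{Statement of the results}

We assume Hypothesis \ref{hyp} from now on.

\begin{thm}\label{thm:count}
After $S$ is replaced by a dense open subscheme, there is $c>0$ such that for every finite field $\F_q$, every $s\in S(\F_q)$ and every large $e$,
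\[
|M_e(\F_q)|=\frac{\Vol(X_s)}{1-q^{-1}}\,q^{\iota e}\bigl(1+O(q^{-ce})\bigr).
\]
Moreover, for every effective divisor $D\subset\PP^1_{\F_q}$ of degree at most $ce$ and every $\eta\in X_s(D)$,
\[
|M_e(\eta)(\F_q)|=\frac{|M_e(\F_q)|}{|X_s(D)|}\bigl(1+O(q^{-ce})\bigr).
\]
In particular, $X_s$ satisfies weak approximation over $\F_q(t)$.
\end{thm}

If $X$ is defined over a number field, this excludes only finitely many primes. The theorem is proved in \S\ref{ss:count}.

\begin{thm}\label{thm:mot}
Over the function field of $S$, the virtual motives $[M_e]\,\LL^{-\iota e}$ converge to $(1-\LL^{-1})^{-1}\Vol_{\rm mot}(X)$. For large $e$ the difference has weights at most $-ce$.
\end{thm}

This is proved in \S\ref{ss:mot}.

\begin{thm}\label{thm:top}
For large $e$, the inclusion of $M_e(\C)$ in the space of continuous maps $S^2\to X(\C)$ of degree $e$ is an isomorphism on rational homology in degrees at most $ce$. The same holds for based maps.
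\end{thm}

This is proved in \S\ref{ss:top}.

\begin{ex}
A general hypersurface of degree $d\leq m-2$ in $\PP^m$, $m\geq4$, has no proper subvariety with $a\geq1$ \cite[Theorem 1.9]{JLR}. So there is a non-zero integer polynomial in the coefficients such that Theorem \ref{thm:count} holds for every such hypersurface over a finite field at which this polynomial does not vanish.
\end{ex}

\begin{ex}
Let $X$ be the double cover of $\mathrm{Gr}(2,5)$ branched along a general quadric section, a sixfold of index $4$ and degree $10$. If a proper subvariety has $a\geq1$, then so does an adjoint rigid one. By adjunction theory (see \cite{LT}) it has dimension $3$, $4$ or $5$ and degree at most $1$, $2$ or $9$ respectively. Divisors have degree at least $10$. In the other two cases the branch equation is a square on some $\PP^3$ or $\mathrm{Gr}(2,4)$. These move in families of dimension $4$, and the condition has codimension at least $6$. So Hypothesis \ref{hyp} holds.
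\end{ex}

\section{The dimension of the non-free locus}\label{sec:dim}

\begin{defi}
Let $0<\varepsilon\leq\min(1,\iota)$. A geometric fibre satisfies $F(\varepsilon)$ if $\dim M_e\leq d(e)$ for all $e$, and if for $e\geq1/\varepsilon$ the locus $\{\mu<\varepsilon e\}\subset M_e$ has dimension at most $(\iota-\varepsilon)e$.
\end{defi}

The first condition, applied to multiple covers, shows that every rational curve has degree at least $2/\iota$.

\subsection{Characteristic zero}

\begin{prop}\label{prop:F0}
The complex variety $X$ satisfies $F(\varepsilon)$ for some $\varepsilon$.
\end{prop}

\begin{proof}
Let $e>0$, and let $U\subset M_e$ be an irreducible component of a stratum on which $y^*T_X$ has constant splitting type. Factor the evaluation map as $U\times\PP^1\dashrightarrow Y\to X$. Here $Y$ is smooth and projective, the first map is dominant with irreducible general fibre, and the second is generically finite onto its image. A general $y\in U$ lifts to a free curve $\tilde y$ on $Y$, so
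\begin{equation}\label{eq:lift}
\dim U\leq-K_Y\cdot\tilde y+n.
\end{equation}
If $Y\to X$ is not birational, this is at most $a_0\iota e+n$.

Suppose that it is birational, and put $\kappa=d(e)-\dim U$. By \eqref{eq:lift} we have $0\leq K_{Y/X}\cdot\tilde y\leq\kappa$ for every choice of the model $Y$. Let $E=y^*T_X$. The kernel of $T_yU\otimes\cO\to E$ has rank $\iota e-\kappa$, degree at least $-\iota e$, and no sections. Its summands therefore have degree at least $-\kappa-1$. Along our curve, the relative tangent sheaf of $U\times\PP^1\to X$ is an extension of $T_{\PP^1}$ by this kernel, because $U$ is stable under $\mathrm{PGL}_2$.

Let $E''=E/E'$ consist of the lowest summands of $E$, up to the first gap in degrees which exceeds $\kappa+1$. The second fundamental form, from the relative tangent sheaf to $\mathcal Hom(E',E'')$, vanishes for degree reasons. As in the Grauert--M\"ulich theorem, $E''$ is then generically induced by a torsion-free quotient $\mathcal Q$ of $T_X$, of some rank $p$. Write $\det\mathcal Q\equiv\cO(a)$. Restriction to a general very free curve gives $a\geq1/h$.

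The image of $\bigwedge^pT_X$ in $\det\mathcal Q$ is $I\otimes\det\mathcal Q$, for an ideal $I$ cosupported in codimension at least two. Since $T_X(A)$ is globally generated, $I$ contains the ideal of a divisor of degree $O(a)$, whose multiplicities are $O(a)$. Hence the order of $I$ along an exceptional divisor is at most $Ca$ times its discrepancy. Taking for $Y$ a model on which $\mathcal Q$ becomes locally free modulo torsion, we get $\deg E''\geq a(e-C\kappa)$. If $\kappa\leq e/2C$, it follows that
\[
\mu(y)\geq\frac{e}{2hn}-n(\kappa+1).
\]
Both conditions of $F(\varepsilon)$ follow.
\end{proof}

\subsection{Reduction modulo $p$}

\begin{prop}\label{prop:Fp}
After shrinking $S$ and decreasing $\varepsilon$, every geometric fibre satisfies $F(\varepsilon)$.
\end{prop}

\begin{proof}
Take $\varepsilon$ from Proposition \ref{prop:F0}. Let $e_0\geq2/\varepsilon$ be a degree to be fixed below, and put $m=\varepsilon e_0/2$. Shrink $S$ so that in each fibre the inequalities of $F(\varepsilon)$ hold in degrees at most $2e_0$, and no rational curve has degree less than $2/\iota$.

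Work in a fibre. Let $e\geq e_0$, and let $U\subset M_e$ be irreducible and locally closed, with $\mu$ constant on it. Choose $0=b_0<\dots<b_r=e$ with $e_i=b_i-b_{i-1}\in[e_0,2e_0]$. Let $w$ be the continuous function with $w(0)=0$ and slope $i$ on $[b_{i-1},b_i]$. For $s\neq0$ consider the cone
\[
\Bigl\{(x_j)\in(\A^{N+1})^{e+1}:\ \sum_js^{w(j)}x_jt^j\text{ represents a point of }U\Bigr\}.
\]
Let $x$ be a general point of a component of its limit at $s=0$. This component has dimension $\dim U+1$. The $i$-th \emph{block} of $x$ is $\sum_{b_{i-1}\leq j\leq b_i}x_jt^{j-b_{i-1}}$. If it is non-zero, it is the product of a binary form of degree $k_i$ and a map $y_i\in M_{e_i-k_i}$. If it is zero, put $k_i=e_i$ and $\mu(y_i)=0$.

An arc through $x$ gives a degenerating family in $U$, whose limit in the coordinate $s^it$ is $y_i$ for each non-zero block. Extend the family to a semistable model containing these components. The other components have total degree $\sum k_i$. A non-constant tree is attached at each zero in $\Gm$ of a non-zero block, so the $i$-th block has at most $\iota k_i/2$ such zeros.

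On a tree of rational curves, a bundle which is nef on each component has no $H^1$, even after twisting down by one smooth point. Twisting by a line bundle on the model and using semicontinuity, we see that $\mu(U)$ is at least the sum of the values of $\mu$ on the components. Hence
\begin{equation}\label{eq:mu}
\mu(U)\geq\sum_i\bigl(\mu(y_i)-Ak_i\bigr).
\end{equation}
Write $\iota e_i+n+1-f_i$ for the dimension of the locus described by the $i$-th block. Then $f_i\geq\iota k_i/2$ and
\[
\sum_if_i\leq\iota e+r(n+1)-\dim U.
\]
If $\mu(y_i)<m$, then either $k_i\geq e_i/2$ or the second condition of $F(\varepsilon)$ applies to $y_i$. In both cases $f_i\geq\varepsilon e_i/4$. Since $\mu(y_i)-Ak_i\geq-Ae_i$, we obtain for every $i$
\[
\mu(y_i)-Ak_i\geq m-A'f_i,\qquad A'=4(A+1)/\varepsilon.
\]
The constant $A'$ does not depend on $e_0$, which we now fix so that $m\geq A'(n+1)+1$. Then \eqref{eq:mu} gives
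\[
\mu(U)+A'(\iota e-\dim U)\geq r\geq e/2e_0.
\]
This proves the second condition with a smaller $\varepsilon$. It also proves the first, because the free locus has dimension $d(e)$.
\end{proof}

\section{The local structure of spaces of quasi-maps}\label{sec:local}

\subsection{Good quasi-maps}

Let $\mathscr C\to\Lambda$ be either $\PP^1_\Lambda$ or the family of projective conics $t_1t_2=s$. Let $L$ be a line bundle of degree $e$ on the fibres, and of degree at least $e/4$ on each component. A \emph{quasi-map} is a non-zero section $x$ of $L^{\oplus(N+1)}$ on a fibre, with values in the affine cone $\widehat X$. Quasi-maps form a scheme $Q$, and $Z=Q/\Gm$ is projective over $\Lambda$.

The zeros of $x$ are its \emph{base points}. On a component where $x\neq0$, dividing by them gives a map $y$ to $X$. The \emph{base degree} is the total multiplicity removed. Call $x$ \emph{admissible} if every base point in the smooth locus has multiplicity at least $2/\iota$. A specialization of maps is admissible, since these multiplicities are degrees of trees of rational curves.

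Fix a small $\varepsilon_1\leq1/8$, specified below. Call $x$ \emph{good} if it is non-zero on each component, has base degree at most $\varepsilon_1e$, and satisfies $\mu(y)\geq\varepsilon e/8$ on each component.

\begin{lem}\label{lem:bad}
In each geometric fibre of $Z$, the admissible quasi-maps of base degree $k$ have dimension at most $\iota e-\iota k/2+O(1)$. For large $e$, the admissible quasi-maps which are not good have dimension at most $(\iota-c)e$.
\end{lem}

\begin{proof}
The maps $y$ depend on at most $\iota(e-k)+O(1)$ parameters, and at most $\iota k/2$ base points can move. If $x$ vanishes on a component, the same count gives $3\iota e/4+O(1)$. If $k\leq\varepsilon_1e$, each $y$ has degree at least $e/8$, and we apply $F(\varepsilon)$.
\end{proof}

\subsection{Local models}

Let $x$ be a good quasi-map and $D$ a relative effective divisor in the smooth locus of $\mathscr C$. Let $\Sigma$ be a finite subset of the fibre which meets every component and contains the base points and the support of $D$. Locally on $\Lambda$, write $D=\sum_{p\in\Sigma}D_p$, with $D_p$ concentrated near $p$.

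Choose general forms $F=(F_1,\dots,F_{N-n})$ of a fixed large degree vanishing on $X$, and general linear coordinates $(u,v)\in\A^{n+1}\times\A^{N-n}$. Put $B=\partial F/\partial v$. Let $B^\sharp$ be its adjugate and $\Delta=\det B$, a form of some fixed degree $\delta\geq1$. We may assume that $\Delta$ does not vanish at the values of $y$ at the points of $\Sigma$. The cone $\widehat X$ is defined by $F=0$ near its points where $\Delta\neq0$. Trivialize $L$ near each $p$.

Following \cite{Dri}, let $N_p$ be the $\Lambda$-scheme of triples $(G,\bar u,\bar v)$ of the following kind.
\begin{itemize}
\item $G$ is a finite relative effective Cartier divisor in the chosen neighbourhood of $p$. Its degree is that of the part of $\operatorname{div}\Delta(x)$ supported at $p$.
\item $\bar u$ is defined modulo $3G+D_p$, and $\bar v$ modulo $2G+D_p$.
\item $\Delta(\bar u,\bar v)$ generates the ideal of $G$, and $B^\sharp F(\bar u,\bar v)=0$ modulo $3G+D_p$.
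\end{itemize}
The last condition does not depend on the lift of $\bar v$. Indeed it implies $F=0$ modulo $2G+D_p$, and changing $v$ by a vector $\xi$ vanishing on $2G+D_p$ then changes $B^\sharp F$ by $\Delta\xi$ modulo $4G+2D_p$. The units on $3G+D_p$ act on $N_p$ by multiplication.

Let $Q'$ parametrize triples $(x',(G_p),(\lambda_p))$ as follows. The point $x'$ is a quasi-map for which $\operatorname{div}\Delta(x')$ is finite. The $G_p$ are open and closed parts of this divisor, of the above degrees and in the chosen neighbourhoods, which together contain all base points. The divisors $G_p+D_p$ are disjoint from each other and from the rest of $\operatorname{div}\Delta(x')$. Finally $\lambda_p$ is a unit on $3G_p+D_p$. The choice of the $G_p$ is \'etale, so $Q'\to Q$ is smooth. Reducing $\lambda_px'$ gives a morphism to the fibre product over $\Lambda$,
\[
\varphi\colon Q'\longrightarrow\prod_{p\in\Sigma}N_p.
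\]
We take $\varepsilon_1$ with $(3\delta+1)\varepsilon_1\leq\varepsilon/8$.

\begin{prop}\label{prop:local}
If $\deg D\leq\varepsilon_1e$, then $\varphi$ is smooth at the points above $x$ for which each $G_p$ is supported at $p$.
\end{prop}

\begin{proof}
We use the infinitesimal criterion, for a small extension $R'\to R$ of Artin local rings with kernel $I$. Suppose given an $R$-point of $Q'$ and a lift $(G'_p,\bar u_p,\bar v_p)$ of its image. Lift the $\lambda_p$ arbitrarily. Near $p$, choose a lift $x'$ of the section such that $\lambda_px'$ reduces to $(\bar u_p,\bar v_p)$. Then $\Delta(x')$ is an equation of $G'_p$, and $B^\sharp F(x')$ has entries in $I\otimes\cO(-3G_p-D_p)$. Subtract $B^\sharp F(x')/\Delta(x')$ from the coordinates $v$. This does not alter them modulo $2G'_p+D_p$, and it gives a lift with $F=0$. That lift has values in $\widehat X$, since this is true at the generic points. Away from $\Sigma$, local lifts exist because $\widehat X\setminus0$ is smooth.

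Two local lifts differ by a section of the sheaf $\cK_0\subset L^{\oplus(N+1)}$ of vectors generically tangent to $\widehat X$ along $x$. Put $G=\sum G_p$. Changing a local lift by a section of $\cK_0(-3G-D)$ preserves the data at $p$. Changing it by a multiple of $x$ can be compensated by changing the lift of $\lambda_p$. So the lifts can be glued if $H^1(\cK)=0$, where
\[
\cK=\cO x+\cK_0(-3G-D).
\]
We have $H^1(\cO)=0$. By the Euler sequence, $\cK/\cO x$ contains with finite colength the direct sum, over the components, of $y^*T_X$ twisted down by a divisor of degree at most $3\delta k+\deg D+1$. Here $k$ is the base degree. This sum has no $H^1$, since $x$ is good.
\end{proof}

The condition that $x'$ have no base point in $G_p$, and any condition on $x'|_{D_p}$ modulo units, can be read on $N_p$. Near a good quasi-map, sheaves defined by such conditions are therefore smooth pullbacks of external products. By (N1), so are their nearby cycles. The factors are equivariant under the units.

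\section{Equidistribution and specialization}\label{sec:equi}

\subsection{Independence of the jets}

\begin{thm}\label{thm:equi}
There is $c>0$ with the following property. In every geometric fibre, for $e$ large and $\deg D\leq ce$, the sheaf $R^i\ev_{D!}\Ql$ on $J_D$ is constant for
\[
i\geq2\bigl(d(e)-n\deg D\bigr)-ce.
\]
\end{thm}

\begin{proof}
\emph{Reduction to one point.} The scheme $J_D$ is the product of the jet spaces at the points of $D$. Let $\pi$ be a projection with smooth connected fibres of dimension $a$. If a sheaf $\cF$ is constant on each fibre, then $\cF\to\pi^*R^{2a}\pi_!\cF(a)$ is an isomorphism. It therefore suffices to prove constancy along each factor. Using $\mathrm{PGL}_2$, we write $D=D'+m\infty$ with $D'\subset\A^1$, fix $\eta\in J_{D'}$, and study
\[
f\colon M_e(\eta)\longrightarrow J=J_{m\infty}.
\]

\emph{The sheaves are lisse.} Let $\Gm$ act on maps by $(\lambda\cdot y)(t)=y(t/\lambda)$. Let $Z^\infty\subset Z$ consist of the $x=\sum x_jt^j$ with $x_e\neq0$. It is affine over $X$, and the action on it is $x_j\mapsto\lambda^{e-j}x_j$. The actions on $Z^\infty$ and $J$ extend to $\lambda=0$, which acts as the projection onto $X$.

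Let $\gamma\colon T\to J$ be a strictly henselian trait, and put
\[
P=\{(x,s)\in(Z^\infty\times\A^1)_T:\ x|_{m\infty}=s\cdot\gamma\}.
\]
This scheme is affine over $T$, and the action $\lambda\cdot(x,s)=(\lambda\cdot x,\lambda s)$ contracts it onto a copy of $T$. Let $\cF$ be the extension by zero of $\Ql$ from the locus where $s\neq0$ and $s^{-1}\cdot x\in M_e(\eta)$. That locus is $\Gm\times(M_e(\eta)\times_JT)$. By (N3), the compactly supported cohomology of the vanishing cycles of $\cF$ is the tensor product of $R\Gamma_c(\Gm)$ with the cone of the specialization map of $\gamma^*Rf_!\Ql$.

We claim that there are no vanishing cycles at $(x,s)$ if $x$ is good. Apply Proposition \ref{prop:local} over the $s$-line, with the divisor $sD'+m\infty$, where $sD'$ is $D'$ dilated by $s$. As $\infty$ is not a base point, $N_\infty$ is locally the space of jets of $\widehat X\setminus0$, which is smooth over $J$. Thus a smooth cover of a neighbourhood of $(x,s)$ in $Z^\infty\times\A^1$ is smooth over $N'\times J$, where $N'=\prod_{p\neq\infty}N_p$. Base change along $N'\times T\to N'\times J$, $\nu\mapsto(\nu,s(\nu)\cdot\gamma)$. We obtain a smooth cover of a neighbourhood in $P$ which is smooth over $N'\times T$. On it $\cF$ is pulled back from $N'$. The claim follows from (N2).

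The vanishing cycles lie in ${}^pD^{\leq d(e)+1}$ and are supported on admissible quasi-maps. By Lemma \ref{lem:bad} and (N1), their cohomology is negligible, uniformly for $\deg D\leq\varepsilon_1e$. If $c$ is small, all specialization maps of $R^if_!\Ql$ are therefore bijective in the stated range. So these sheaves are lisse.

\emph{Every lisse sheaf $\mathcal L$ on $J$ is constant.} The normal bundle of $X\subset J$ is an iterated extension of copies of $T_X$, so a very free curve of $X$ is very free in $J$. Hence there is a dominant map $g\colon V\times\PP^1\to J$, with $V$ connected, which sends $V\times0$ to one point of $X$. The pullback of $\mathcal L$ by $(\lambda,v,t)\mapsto\lambda\cdot g(v,t)$ is constant on $\A^1\times V\times0$. It is thus constant on $\A^1\times V\times\PP^1$.

It follows that the pullback of $\mathcal L$ by the action $\A^1\times J\to J$ is geometrically constant on the generic fibre over $J$. Its restrictions to $\lambda=0$ and $\lambda=1$ therefore agree at the generic point of $J$. The first is constant because $X$ is simply connected. The second is $\mathcal L$, and $J$ is normal.
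\end{proof}

By $F(\varepsilon)$, the theorem remains true after removing any closed subset of $\{\mu<\varepsilon e\}$. It then holds on each connected component of what remains.

\subsection{Independence of the characteristic}

Let $T\to S$ be a strictly henselian trait with algebraically closed residue field, closed point $s$ and geometric generic point $\bar\eta$. Let $o\in X(T)$, and let $R_e\subset M_e^\circ$ be the smooth $T$-scheme of very free maps with $y(\infty)=o$.

\begin{thm}\label{thm:spec}
For large $e$, the specialization map $H^i(R_{e,\bar\eta},\Ql)\to H^i(R_{e,s},\Ql)$ is bijective for $i\leq ce$.
\end{thm}

\begin{proof}
Let $j$ be the inclusion in $Z$ of the scheme of all maps with $y(\infty)=o$, and let $\cF=\Psi(j_!\Ql)$. Up to a negligible complex, $R\Gamma(Z_s,\cF)$ is $R\Gamma_c(R_{e,\bar\eta})$. The scheme $R_{e,s}$ is open in $\supp\cF$, and $\cF=\Ql$ on it. By Poincar\'e duality it suffices to show that its complement contributes a negligible complex. By (N1) and Lemma \ref{lem:bad}, we need only consider the strata of base degree $k$ with $1\leq k\leq c_1e$, where $c_1>0$ is as small as we wish.

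\emph{A local vanishing.} Take $D=[\infty]$. Let $p$ be a base point of multiplicity $k_p\geq1$. Lift it to $T$ (to $\infty$ if $p=\infty$), and choose a coordinate $t$ on $\PP^1_T$ vanishing there. A point of $N_p$ is a monic polynomial $g$ of degree $\delta k_p$ together with a vector $\bar x$ of polynomials of bounded degree. They satisfy closed conditions and the non-vanishing of a resultant, so $N_p$ is affine. Let $\Gm$ act by
\[
(g,\bar x)\longmapsto\bigl(\lambda^{-\delta k_p}g(\lambda t),\ \lambda^{-k_p}\bar x(\lambda t)\bigr).
\]
The attracting locus is given by $g=t^{\delta k_p}$ and $\bar x=t^{k_p}\hat y$. On it, the equations say exactly that the $v$-coordinates of $\hat y$ are those determined from its $u$-coordinates by $F=0$. So it is a space of jets of $\{F=0,\ \Delta\neq0\}$, and the map to the fixed locus is $\hat y\mapsto\hat y(0)$.

The factor of $j_!\Ql$ on $N_p$ is equivariant. It vanishes on the attracting locus, where there is always a base point. By (N3), its nearby cycles have no compactly supported cohomology on the jets with a given value $\hat y(0)$. They are also equivariant under the units. Hence, on the space $J'$ of jets of $X$ with a given value, they define a complex $\cH$ with
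\begin{equation}\label{eq:cusp}
R\Gamma_c(J',\cH)=0.
\end{equation}

\emph{The stratum of base degree $k$.} Up to a universal homeomorphism it is $\mathrm{Sym}^k\PP^1\times M_{e-k}$. Fix the base divisor and one of its points $p$. Fix $y(p)$, and the jet of $y$ of length $3\delta k_{p'}+1$ at every other point $p'$ which is a base point or is $\infty$. These data vary in spaces of dimension $O(k)$. So it suffices to bound the cohomology of each fibre $Y$, at a cost of $O(k)$ in the degree.

By Proposition \ref{prop:local}, on the good part of $Y$ the complex $\cF$ is the tensor product of $\ev^*\cH$ with a constant complex, where $\ev\colon Y\to J'$. Both factors lie in degrees $O(k)$. By Lemma \ref{lem:bad} we may replace the good part by $Y$, with a negligible error if $c_1$ is small. Finally,
\[
R\Gamma_c(Y,\ev^*\cH)=R\Gamma_c(J',\cH\otimes R\ev_!\Ql).
\]
By Theorem \ref{thm:equi}, the cohomology sheaves of $R\ev_!\Ql$ in degrees above $(2\iota-c)e$ are constant. By \eqref{eq:cusp} they contribute nothing. The other sheaves contribute in degrees at most $(2\iota-c)e+O(k)$, which suffices for small $c_1$.
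\end{proof}

\section{The topology of spaces of rational curves}\label{sec:top}

In this section the base field is $\C$, and homology has rational coefficients.

\subsection{Gluing}

Fix $o\in X$. Let $T_e\subset M_e^\circ$ be defined by $y(0)=y(\infty)=o$, and let $\cT_e$ be the corresponding space of continuous maps. By Theorem \ref{thm:equi} and duality, on the locus where $\ev_D$ is smooth, the homology of its fibres is a constant local system in degrees at most $ce$. In particular, for $e$ at least some $e_0$, the irreducible components of $M_e$ correspond bijectively to the connected components of $T_e$. Let $\Pi$ be the set of these components, for all $e\geq e_0$.

At a tree of free curves, the space of maps is smooth over the space of deformations of the source. So we may attach a curve $\sigma\in T_k$ at the point $0$ of the members of a compact family in $T_e$, and smooth the node, uniquely up to homotopy. The new marked point is the point $0$ of $\sigma$. This gives
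\[
\sigma_0\colon H_*(T_e)\longrightarrow H_*(T_{e+k}),
\]
which depends only on the component of $\sigma$. It is compatible with concatenation $\cT_e\to\cT_{e+k}$, a homotopy equivalence. Conjugating by $t\mapsto1/t$ gives an operation $\sigma_\infty$, which commutes with $\sigma_0$. Gluing is associative and makes $\Pi$ a semigroup. This semigroup is commutative, because $t\mapsto1/t$ preserves the components of $M_e$.

\subsection{The stable homology}

\begin{prop}\label{prop:runge}
For $\sigma\in\Pi$ of degree $k$ and any $e$, the map
$\varinjlim_jH_*(T_{e+jk})\to\varinjlim_jH_*(\cT_{e+jk})$
between the limits along $\sigma_0$ is bijective.
\end{prop}

\begin{proof}
Let $O$ be a small ball around $o$. Let $T^O_e$ and $\cT^O_e$ be the spaces of free holomorphic maps and of continuous maps which send $0$ and $\infty$ into $O$. For large $e$ they have the homology of $T_e$ and $\cT_e$ in degrees at most $ce$. Let $\beta\colon(K,K_0)\to(\cT_e,T_e)$ be a map from a finite polyhedral pair. It suffices to show that, after enough copies of $\sigma$ are glued on, $\beta$ induces zero on $H^*(\cT^O,T^O)$. We may assume that a neighbourhood $K_1$ of $K_0$ maps to $T_e$. Replacing $\sigma$ by a multiple, we may assume that $k$ is large compared with $\dim K$.

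\emph{Step 1: approximation outside small discs.} Let $\widetilde X\subset X\times\PP^{N\vee}$ be the affine variety of pairs $(x,\xi)$ with $\xi(x)\neq0$. Embed it in some $\C^{m_1}$. By the Docquier--Grauert theorem (see \cite{For}), a neighbourhood of it has a holomorphic retraction $(\pi,\pi')$ onto $\widetilde X$. Each $\beta_\kappa$ lifts to $(\beta_\kappa,\overline{\beta_\kappa})$. Approximate these lifts uniformly by a family of smooth maps $b_\kappa\colon\PP^1\to\C^{m_1}$, constant near $\infty$.

Let $z_1,\dots,z_\nu$ be the points of the grid $\omega(\Z[i]+\frac{1+i}2)$ in a disc containing the supports of the $\bar\partial b_\kappa$. Fix $\theta\in(0,1/8)$ and put $\rho=\theta\omega$. Consider the Riemann sums, on this grid, of the Cauchy--Green formula for $b_\kappa$. They are rational functions $f_\kappa$ with poles at the $z_j$. As $\omega\to0$, they converge to $b_\kappa$ uniformly outside the discs $|z-z_j|<\rho/2$.

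Cover $\beta(K_0)$ by finitely many charts of $M_e^\circ$. Compose translations in these charts, multiplied by cut-off functions of $\kappa$ supported in the interior of $K_1$. We get deformations $\beta_{\kappa,v_2}$ of $\beta_\kappa$, holomorphic in a small vector $v_2$, such that $v_2\mapsto\beta_{\kappa,v_2}(z)$ is a submersion for $\kappa\in K_0$. Choose $\chi\geq0$ on $K$ with zero set $K_0$, and put
\[
\Gamma^0(\kappa,z,v)=\pi\bigl((\beta_{\kappa,v_2}(z),\overline{\beta_\kappa(z)})+\chi(\kappa)v_1\bigr)
\]
for $v=(v_1,v_2)$ in a small ball $\mathbf B\subset\C^m$. This map is a holomorphic submersion in $v$, equals $\beta_\kappa(z)$ at $v=0$, and is holomorphic in $z$ when $\kappa\in K_0$.

Let $\chi'\colon K\to[0,1]$ be supported in $K_1$, and equal to $1$ on $K_0$ and on the supports of the cut-offs. Define $\Gamma$ by replacing the pair in the formula above with
\[
\chi'\cdot(\beta_{\kappa,v_2},\pi'f_\kappa)+(1-\chi')f_\kappa.
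\]
Outside the discs, $\Gamma$ is holomorphic in $(z,v)$. It equals $\Gamma^0$ over $K_0$. For fixed $\theta$, it can be made arbitrarily close to $\Gamma^0$, with $\omega$ arbitrarily small.

\emph{Step 2: a homological choice of bubbles.} Let $W$ be the space of maps $w$ in the component $\sigma$ which have $\mu(w)\geq2$ and are constant on the divisor $3\infty$. Evaluation at $\infty$ is a submersion $W\to X$, of some relative dimension $d_W$. Let $\overline{\C}$ be the compactification of $\C$ to a closed disc, so that $\beta$ maps $K\times\overline\C$ to $X$. By Theorem \ref{thm:equi} and the choice of $k$, restriction to $K\times0$ is an isomorphism on
\[
H^{2d_W}_c\bigl((K\times\overline\C)\times_XW\bigr).
\]
Choose a section of $W$ near $o$, called the standard section. Its Thom class over $K\times0$ extends to a class $\mathfrak u$ in this group. By continuity of cohomology, $\mathfrak u$ is that Thom class over a neighbourhood of $K\times0$. All this already holds with $W$ replaced by a relatively compact open subset $W_1$. The set $W_1$ does not depend on the grid.

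\emph{Step 3: filling the discs.} Let $\mathcal A$ be the Banach space of maps $\{|\zeta|\geq1\}\to\C^m$ which are holomorphic inside, H\"older continuous of a fixed exponent, and $O(\zeta^{-3})$ at infinity. Consider $g=\Gamma^0(\kappa,z,\cdot)$ and $w\in\overline{W_1}$ with $w(\infty)=g(0)$. On the orthogonal complement $E$ of $\ker dg(0)$, the map $g$ is a chart. After one rescaling of $\zeta$, common to all $w$, we have $w=g\circ\xi^0$ for $|\zeta|\geq1$. Here $\xi^0\in\mathcal A$ has values in $E$ and is as small as we wish.

Let $g'(\zeta,v)$ be holomorphic for $\frac12<|\zeta|<2$ and $v\in\frac12\mathbf B$, and uniformly close to $g(v)$. Consider the equation
\[
g'(\zeta,\xi(\zeta))=w'(\zeta)\qquad(|\zeta|=1).
\]
The unknowns are an $E$-valued $\xi\in\mathcal A$ near $\xi^0$ and a holomorphic disc $w'$ near $w|_{|\zeta|\leq1}$. The linearization at $(g,\xi^0,w)$ is the \v Cech differential of $w^*T_X(-3\infty)$, which is surjective. Require $\xi-\xi^0$ to be $L^2$-orthogonal to its kernel. The implicit function theorem then gives a unique solution $\xi=\mathcal S(g')$, holomorphic in $g'$ and continuous in $(g,w)$. By compactness, its domain of definition and its Lipschitz constant are uniform.

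Choose $w_j\in W_1$ with $w_j(\infty)=\beta_\kappa(z_j)$. We solve the system $\xi_j=\mathcal S(g'_j)$, where
\[
g'_j(\zeta,v)=\Gamma\Bigl(\kappa,\ z_j+\rho\zeta,\ v+\sum_{i\neq j}\xi_i\bigl(\zeta+\tfrac{z_j-z_i}{\rho}\bigr)\Bigr).
\]
The series $\sum|z|^{-3}$ converges over a plane lattice. So the inner sum is at most $C\theta^3\max\|\xi_i\|$, with $C$ independent of the grid. Choose $\theta$ small, and then the approximation of Step 1 fine enough. The system is then a fixed point problem for a contraction.

Its solution defines a holomorphic map $y\colon\PP^1\to X$. This map is $\Gamma(\kappa,z,\sum_j\xi_j((z-z_j)/\rho))$ outside the discs of radius $\rho$, and is given by the $w'_j$ inside them. It sends $0$ and $\infty$ into $O$. It is free, because translating $v$ by a constant gives a holomorphic deformation which moves $y(\infty)$ in every direction.

For $\kappa\in K_0$ and $\lambda\in[0,1]$, the same construction applies to $\Gamma^0(\kappa,\lambda z,v)$, with $w_j(\infty)=\beta_\kappa(\lambda z_j)$. For $\lambda=0$ it applies to every $\kappa\in K$.

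\emph{Step 4: conclusion.} For small $\lambda_0>0$, put $P=K\times[\lambda_0,1]$ and $P'=(K\times1)\cup(K_0\times[\lambda_0,1])$. Let $\widetilde P\to P$ be the space of choices of $(w_1,\dots,w_\nu)$. Inserting the $w_j$ into $\beta_\kappa(\lambda z)$ defines a map $G\colon\widetilde P\to\cT^O_{e+\nu k}$. Over $P'$, it is uniformly close to the holomorphic maps of Step 3. After a small homotopy we may assume that it equals them there.

Let $\mathfrak u_j$ be the pullback of $\mathfrak u$ by $(\kappa,\lambda z_j,w_j)$. For $\alpha\in H^*(\cT^O,T^O)$, integrate $G^*\alpha\cup\mathfrak u_1\cup\dots\cup\mathfrak u_\nu$ along the fibres of $\widetilde P$. The result lies in $H^*(P,P')=0$. Its restriction to $K\times\lambda_0$ is the pullback of $\alpha$ by the family obtained from the standard section. So this pullback vanishes.

It remains to identify that family. As $\lambda_0\to0$, it converges to the nodal family $y_\kappa\cup\beta_\kappa$, where $y_\kappa$ is the solution for $\lambda=0$. Over $K_0$ this is a convergence of holomorphic maps. As $\theta\to0$, the $y_\kappa$ converge uniformly in $\kappa$ to a single comb, with constant handle and $\nu$ free teeth in $\sigma$. So $\kappa\mapsto y_\kappa$ is null-homotopic among free curves with $y(\infty)=o$ and $y(0)\in O$, and it lies in the component $\nu\sigma$. Our family is therefore $\beta$ with $\nu$ copies of $\sigma$ glued on.
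\end{proof}

\subsection{Irreducible components}

We fix $\sigma\in T_k$ with $k\geq e_0$.

\begin{lem}\label{lem:pi0}
For large $e$, the space $T_e$ is non-empty and $\sigma_0\colon H_0(T_{e-k})\to H_0(T_e)$ is surjective.
\end{lem}

\begin{proof}
Non-emptiness follows from Proposition \ref{prop:runge}. We first show that a component $U$ of large degree $e$ is a sum of two elements of $\Pi$.

Take the family $t_1t_2=s$, with $L$ of degree at least $3e/8$ on both components. The closure of $U\times\Gm$ in $Z$ has a special fibre of pure dimension $d(e)$. By Lemma \ref{lem:bad} its general points are good. So some family in $U$ has a stable limit with two components of degree at least $e/4$. Choose a node separating them. After base change and blowing up, there are two adjacent contracted components at this node. Contract all the others.

This gives a limit point in the space $Z$ attached to a new bidegree, and this quasi-map has no base point at the node. The general point of a component of the limit of $U$ through it is good, and has no base point at the node either. Such quasi-maps with base degree $k'$ have dimension at most $d(e)-\iota k'/2$. So $k'=0$, and $U$ is obtained by gluing two very free curves of degree at least $e/4$.

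Thus $\Pi$ is finitely generated. Let $\tau$ be a generator. By Proposition \ref{prop:runge} for $\tau$, two components of equal degree become equal after adding a multiple of $\tau$. Apply this to a large multiple of $\tau$ and an element of $\sigma+\Pi$ of the same degree. We find that some multiple of $\tau$ lies in $\sigma+\Pi$. Every element of large degree contains such a multiple of some generator.
\end{proof}

\subsection{A superadditivity estimate}

Let $E_e$ be the cone of $\sigma_\infty\colon C_*(T_{e-k})\to C_*(T_e)$, and let $r(e)$ be the lowest degree in which it has homology. By symmetry, $\sigma_0$ gives the same number. Write $e=e_1+e_2$ with $e_1,e_2\geq3e/8$, and put $m(a,b)=\max(0,\iota(a+b)-n-1)$.

\begin{prop}\label{prop:double}
There is $c>0$ such that, for large $e$, the cone of $\sigma_0\colon E_{e-k}\to E_e$ has no homology in degrees below
\[
r_2(e)=\min\Bigl(ce,\ \min_{0\leq a,b\leq e/8}\bigl[r(e_1-a)+r(e_2-b)+m(a,b)\bigr]\Bigr).
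\]
\end{prop}

\begin{proof}
\emph{Step 1: an algebraic model for the two gluings.} Choose $l>k$ with $H^0(\sigma^*T_X(-l\cdot0))=0$. Identify the jets of length $l$ at $o$ with an affine space. Let $V$ be an affine subspace through the jet of $\sigma$, complementary to $H^0(\sigma^*T_X(-0))$. It has codimension $\iota k$, and $\sigma$ is an isolated reduced point among the maps with jet in $V$.

Let $\mathscr C$ be the family $t_1t_2=s$, with $L$ of bidegree $(e_1,e_2)$ and marked sections $t_1=\infty$ and $t_2=\infty$. Let $s_1,s_2$ be coordinates on $\A^2$. In $\mathscr C\times\A^2$, blow up the section $t_i=\infty$ over $s_i=0$. Its strict transform has the local coordinate $1/s_it_i$. Let $\cM\to\A^3$ parametrize the maps of degree $e$ from the fibres such that
\begin{itemize}
\item the jets along both sections lie in $V$;
\item the restriction to each exceptional curve is $\sigma$;
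\item when $s=0$, the two halves of the curve have degrees $e_1$ and $e_2$.
\end{itemize}
Outside a subset of dimension at most $(\iota-c)e$, it is smooth of relative dimension $f=d(e)-2(n+\iota k)$. Let $\cK$ be the direct image with compact supports of $\Q$ on $\A^3$.

In the top $ce$ degrees, the cohomology sheaves of $\cK$ are locally constant on the coordinate strata. On the open stratum this follows from Theorem \ref{thm:equi}. On each other stratum, the torus rescaling $t_1$ and $t_2$ acts transitively.

By Theorem \ref{thm:equi} again, in low degrees the condition $V$ has the same effect on homology as the condition that the value be $o$. So over $s=1$, the smooth parts of the fibres have the homology of $T_{e-2k}$, $T_{e-k}$, $T_{e-k}$ and $T_e$, and the maps between them are $\sigma_0$ and $\sigma_\infty$. The smooth part of $\cM$ over the quadrant $\Theta=[0,\infty)^2$ is a manifold with corners. Its homology relative to its boundary is that of the total cone of this square, which is the cone in the statement. By duality, this homology in degree $i<ce$ is
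\begin{equation}\label{eq:theta}
H_c^{2f+2-i}(\Theta,\cK|_{s=1})=H_c^{2f+2-i}(\Theta,\Psi\cK).
\end{equation}
Here $\Psi$ is taken along $s=0$, and the equality follows from the local constancy on strata.

\emph{Step 2: stratification.} Contracting the exceptional curves gives a morphism $\cM\to\A^2\times Z$ which is injective on points. Let $\cG$ be the direct image with compact supports of $\Q$. Since $Z$ is proper, \eqref{eq:theta} is the cohomology with compact supports of $\Psi\cG$ on $\Theta\times Z_0$. Stratify $Z_0$ by the multiplicities $(a,b)$ of the base point at the node on the two branches. By (N1) and Lemma \ref{lem:bad}, we may discard the quasi-maps which are not good, and the strata with $a+b>c_1e$, for any fixed $c_1>0$.

Apply Proposition \ref{prop:local}, with the node in $\Sigma$ and with $D$ equal to $l$ times the marked sections. The conditions defining $\cM$ at a marked section can be read on its local model. Indeed, let $x_j$ be the Taylor coefficients of $x$ there. The coefficients of the map on the blown-up curve are $\tilde x_j=s_i^{j-k}x_j$. So a point of $\cM$ consists of $x$ and of vectors $\tilde x_0,\dots,\tilde x_{k-1}$ with $x_j=s_i^{k-j}\tilde x_j$, subject to conditions on the first $l$ coefficients and on base points.

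The local models at points other than the node do not depend on $s$. So $\Psi$ acts only on the factor at the node. On the good part of the stratum $(a,b)$, the natural map is therefore an isomorphism
\begin{equation}\label{eq:prod}
\ev^*\cH\otimes(\cG_1\boxtimes\cG_2)\simeq\Psi\cG.
\end{equation}
Here $\cG_1$ and $\cG_2$ are the analogues of $\cG$ for one component with one marked section, in degrees $e_1-a$ and $e_2-b$. The complex $\cH$ comes from the local model at the node and lies in degrees $O(a+b+1)$. It lives on the space $\widetilde J$ of jets of $x$ at the node modulo units, of length $O(a+b+1)$. Let $J_1$ and $J_2$ be the spaces of jets of the two maps at the node. Then $\widetilde J$ is a $\Gm$-torsor over $J_1\times J_2$ if $a,b>0$, and it is $J_1\times_XJ_2$ if $a=b=0$. We partition $X\times X$ so that one choice of $F$ and of coordinates serves on each piece, and argue on each piece.

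If $c_1$ is small, Lemma \ref{lem:bad} allows us to use the left side of \eqref{eq:prod} on the whole stratum, with a negligible error. Its cohomology is
\begin{equation}\label{eq:term}
R\Gamma_c\bigl(\widetilde J,\ \cH\otimes(\cD_1\boxtimes\cD_2)\bigr),
\end{equation}
where $\cD_i$ is the direct image with compact supports on $J_i$ of $\cG_i|_{s_i\in[0,\infty)}$.

\emph{Step 3: degrees.} Put $d_1=d(e_1-a)-\dim J_1$ and $d_2=d(e_2-b)-\dim J_2$. By Theorem \ref{thm:equi}, applied over $s_1=0$ and over $s_1>0$, the cohomology sheaves of $\cD_1$ are constant in the top $ce$ degrees. Integrating over the affine space of jets with value $o$ identifies their stalks, as in Step 1, with the homology of the cone of $\sigma_0$ in degree $e_1-a$. Hence $\cD_1$ lies in degrees at most
\[
2(d_1-n-\iota k)+1-\min(r(e_1-a),ce),
\]
and likewise for $\cD_2$.

To bound $\cH$, consider the good quasi-maps of the stratum with no base point away from the node. They form a space of dimension at most $d(e)+n+1-\iota(a+b)$. It is smooth over $\widetilde J$ of relative dimension $d_1+d_2$, and it surjects onto $\widetilde J$ by Theorem \ref{thm:equi}. On it, $\ev^*\cH$ is the restriction of the nearby cycles of the constant sheaf on $M_e$, extended by zero. These lie in ${}^pD^{\leq d(e)}$ and in non-negative degrees. So the support of their $j$-th cohomology sheaf on this space has dimension at most $d(e)-j$, and also at most $d(e)-m(a,b)$. Adding the two bounds gives
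\[
j+2\dim\supp\cH^j(\cH)+2d_1+2d_2\leq2d(e)-m(a,b).
\]
Therefore \eqref{eq:term} lies in degrees at most $2f+2-r_2(e)$. By \eqref{eq:theta}, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:top}}\label{ss:top}

By Proposition \ref{prop:runge}, $\sigma_\infty$ becomes bijective in the limit along $\sigma_0$. So
\begin{equation}\label{eq:torsion}
\varinjlim\nolimits_jH_*(E_{e+jk})=0.
\end{equation}

We first show that $r(e)\to\infty$. Lemma \ref{lem:pi0} gives $r(e)\geq1$ for large $e$. Suppose that $r(e)\geq i\geq1$ for large $e$. Then $r_2(e)\geq2i>i$ for large $e$, so $H_i(E_{e-k})\to H_i(E_e)$ is surjective. These spaces have finite dimension, so by \eqref{eq:torsion} they eventually vanish.

Choose $e_*$ such that, for $e\geq e_*$, Proposition \ref{prop:double} applies and $r(e)\geq3$. Put $\lambda=\min(1/4e_*,\ \iota/(n+1),\ c/4)$. We prove by induction on $i\geq3$ that
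\[
r(e)\geq\min(i,2+\lambda e)\qquad\text{for all }e\geq e_*.
\]
Assume this for $i$, and let $2+\lambda e>i$. Then $\lambda e>1$, so $e/4\geq e_*$. Let $e'\geq e$. We have $\lambda(a+b)-m(a,b)\leq1$. So each term in the definition of $r_2(e')$ is at least $\min(i+2,3+\lambda e')$, which exceeds $i+1$. Thus $\sigma_0$ is injective on $H_i(E_{e'})$ for every $e'\geq e$. By \eqref{eq:torsion} we get $H_i(E_e)=0$, which completes the induction.

Hence $r(e)\geq2+\lambda e$, and Proposition \ref{prop:runge} shows that $H_i(T_e)\to H_i(\cT_e)$ is bijective for $i\leq\lambda e$. Now compare the Leray spectral sequences of evaluation at $0$ and $\infty$, using Theorem \ref{thm:equi}. This gives the theorem for $M_e^\circ$ and for the spaces $R_e$, with any base point. Finally, for large $e$ the scheme $M_e$ and its based version have the expected dimension, so they are local complete intersections. Their constant sheaves are thus perverse up to a shift. Removing a closed subset of codimension at least $ce$ then does not change their cohomology in degrees below $ce-1$. \qed

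\section{The number of rational curves}\label{sec:count}

\subsection{The stable Euler characteristic}

Let $s\in S(\F_q)$. By inverting finitely many primes on $S$, we may assume that $q$ is as large as we wish. Let $\chi$ and $\chi_c$ denote Euler characteristics in the Grothendieck ring of Frobenius modules, graded by the weight \cite{Del}, and let $\LL=[\Ql(-1)]$. Let $\tau$ be the $\ell$-adic realization at $s$ of $(1-\LL^{-1})^{-1}\LL^{-n}\Vol_{\rm mot}(X)$.

\begin{prop}\label{prop:euler}
For large $e$, the classes $\chi_c(M_e)\LL^{-d(e)}$ and $\tau$ agree in weights at least $-ce$.
\end{prop}

\begin{proof}
Put $\Exp(a)=\exp(\sum_r\Phi_r(a)/r)$, with inverse $\Log$. A free graded-commutative algebra whose generators have Euler characteristic $a$ has Euler characteristic $\Exp(a)$.

Choose $o\in X_s(\F_q)$. Since $S$ is smooth over $\Z$, there is a strictly henselian trait joining its generic point to a geometric point over $s$. Lift $o$ to this trait.

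We use $\ell$-profinite \'etale homotopy types over $\overline\F_q$ \cite{AM,Lur}. By smooth proper base change, those of $X_s$ and $\PP^1$ are the $\ell$-completions of $X(\C)$ and $S^2$. Let $\pi^i$ be the $\Ql$-dual of the $i$-th homotopy group of the first, so that $\pi^2=\Ql(-1)$. The cohomology of its loop space is free on the $\pi^{i+1}$, placed in degree $i$. The bar spectral sequence shows that $\pi^i$ has weights at least $i$, and that the loop space has Euler characteristic $\chi(X)^{-1}$. So
\[
\Log\chi(X)=\sum_{i\geq2}(-1)^i[\pi^i].
\]

Let $\Omega_e$ be the component of degree $e$ of the space of pointed maps between the two completions. It is the $\ell$-completion of the corresponding component of $\Omega^2X(\C)$. Its cohomology is free on the duals of its homotopy groups. Frobenius acts by conjugation, and $\pi_2(\PP^1)=\Z_\ell(1)$. So the generators in degree $i\geq1$ form the module $\pi^{i+2}(1)$, and
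\[
\chi(\Omega_e)=\Exp\bigl(\LL^{-1}\Log\chi(X)-1\bigr).
\]
The evaluation $R_e\times\PP^1\to X$ induces a Frobenius-equivariant map $H^*(\Omega_e)\to H^*(R_{e,\overline\F_q})$. It is compatible with specialization, because the evaluation is defined over the trait. By Theorem \ref{thm:spec} and \S\ref{ss:top}, it is bijective in degrees at most $ce$.

On a smooth variety, $H^i$ has weights at least $i$. Theorem \ref{thm:equi} for $D=[\infty]$ therefore gives, in weights at most $ce$,
\[
\chi(M_e^\circ)=\chi(X)\chi(R_e)=\Exp\bigl((1+\LL^{-1})\Log\chi(X)-1\bigr).
\]
Now dualize, and note that $M_e\setminus M_e^\circ$ has negligible cohomology. Put $b=\Log\bigl((1-\LL^{-1})\chi(X)\LL^{-n}\bigr)$, which has weights at most $-3$. In weights at least $-ce$ we obtain
\[
\chi_c(M_e)\LL^{-d(e)}=(1-\LL^{-1})^{-1}\Exp\bigl((1+\LL)b\bigr).
\]
The relation $\sum_{r\mid m}r\psi_r=1+\LL^m$ gives $\Exp((1+\LL)b)=\prod_r\Phi_r(\Exp b)^{\psi_r}$. By \eqref{eq:vmot}, the right side above is $\tau$.
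\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}\label{ss:count}

We first show that $\chi_c(M_e(\eta))$ is a signed sum of at most $C^e$ Frobenius eigenvalues when $\deg D\leq e$. For $j\leq e$, let $Z_j(\eta)$ be the space of quasi-maps of degree $j$, modulo scalars, whose restriction to $D$ represents $\eta$. It is a disjoint union of $O(e)$ affine schemes, each given by $O(e)$ equations of bounded degree in $O(e)$ variables. By \cite{Kat}, the sum of its compactly supported Betti numbers is at most $C^e$. Separating the base divisor gives
\[
\sum_j\chi_c(M_j(\eta))t^j=(1-t)(1-\LL t)\sum_i\bigl[\mathrm{Sym}^iH^0(D_{\overline\F_q},\Ql)\bigr]t^i\ \sum_j\chi_c(Z_j(\eta))t^j.
\]
The $i$-th symmetric power has dimension at most $2^{i+\deg D}$, which proves the bound.

Let $\tau_w$ be the trace of Frobenius on the part of $\tau$ of weight $-w$, and put $\tau(u)=\sum_w\tau_wu^w$. This series is given by the product \eqref{eq:vmot}, with each class of weight $-w$ multiplied by $u^w$. Put $z=|u|q^{-1/2}$. The $r$-th factor is $1+O(z^{3r})$ and its exponent is $O(z^{-2r})$. So there is $z_0>0$, independent of $q$, such that $\tau(u)$ is holomorphic and equal to $1+O(z)$ for $z\leq z_0$. Cauchy's estimates give $\tau_w=O((z_0q^{1/2})^{-w})$. For large $q$ we may take $u=1$, and we find
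\[
\tau(1)=\frac{q^{-n}\,\Vol(X_s)}{1-q^{-1}}=1+O(q^{-1/2}).
\]
Proposition \ref{prop:euler} and the trace formula now give
\[
q^{-d(e)}|M_e(\F_q)|=\tau(1)+O(C^eq^{-ce/2}).
\]
For large $q$ the error is $O(q^{-ce/4})$. This proves the first formula.

By Theorem \ref{thm:equi}, the classes $\chi_c(M_e(\eta))$, for $\eta\in X_s(D)$, agree in weights above $2(d(e)-n\deg D)-ce$. So the numbers of points differ by $O(C^eq^{d(e)-n\deg D-ce/2})$. Their average is $|M_e(\F_q)|/|X_s(D)|$, and $|X_s(D)|\leq(2q^n)^{\deg D}$ for large $q$. This proves the second formula. Weak approximation follows because $X_s$ is proper. \qed

\subsection{Proof of Theorem \ref{thm:mot}}\label{ss:mot}

Fix a large $e$. On a dense open subset of $S$, the part of any given weight of the $\ell$-adic realization of
\[
[M_e]\LL^{-d(e)}-(1-\LL^{-1})^{-1}\LL^{-n}\Vol_{\rm mot}(X)
\]
is a virtual lisse sheaf. For weights at least $-ce$, Proposition \ref{prop:euler} shows that all its Frobenius traces vanish. By the Chebotarev density theorem its class is zero. \qed

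\subsection{The anticanonical height zeta function}

Let $i_X=\iota h$ be the index of $X$, and let $Z_{\rm H}(t)=\sum_e|M_e(\F_q)|\,t^{\iota e}$. By Theorem \ref{thm:count}, the series $(1-(qt)^{i_X})Z_{\rm H}(t)$ converges on a disc of radius greater than $q^{-1}$. Its value at $q^{-1}$ is $(1-q^{-1})^{-1}\Vol(X_s)$. So the poles of $Z_{\rm H}$ on the circle $|t|=q^{-1}$ are simple, and they are exactly the roots of $(qt)^{i_X}=1$.

Likewise, by Theorem \ref{thm:mot}, the series $(1-(\LL t)^{i_X})\sum_e[M_e]\,t^{\iota e}$ converges at $t=\LL^{-1}$ to $(1-\LL^{-1})^{-1}\Vol_{\rm mot}(X)$. The questions of \cite[\S5.9]{Bou10} are stated for index one to simplify the formulas. With the adjustment above for the index, they have a positive answer for our varieties over $\PP^1$, and no closed subset has to be removed.

\end{document}
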